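\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\G}{\Gamma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}

\title{Stability of cocompact lattices on $\tilde{A}_n$ buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
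We show that for all sufficiently large $d$, every group acting properly and cocompactly on a thick, locally finite building of type $\tilde{A}_{d-1}$ is flexibly Hilbert--Schmidt stable. This applies to every cocompact lattice in $\PGL_d(\F_q(\!(t)\!))$, for every $q$, and so gives infinite, residually finite, flexibly stable groups with property~(T). We then deduce that a central extension of $\SU_d(\Z[i,1/5])$ by a cyclic group of order $4$ is not hyperlinear. The proof corrects an almost flat connection on the building by replacing the fibre at each vertex with a spectral subspace of the Laplacian of its link.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $d=n+1\geq 4$ and let $\Delta$ be a thick, locally finite building of type $\tilde{A}_n$. The link of a vertex of $\Delta$ is the flag complex of proper non-zero subspaces of $\F_q^d$, for some prime power $q$. We say that a group $\G$ acts \emph{geometrically} on $\Delta$ if it acts by automorphisms, with finite vertex stabilisers and finitely many orbits of vertices. The action may have a finite kernel.

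The main examples are the cocompact lattices in $\PGL_d(K)$, where $K$ is a non-archimedean local field. These exist by Borel--Harder \cite{BH}. For $K=\F_q(\!(t)\!)$, Cartwright and Steger \cite{CS} constructed lattices which are simply transitive on vertices. Capdeboscq, Rumynin and Thomas \cite{CRT} constructed lattices $\G_0'\leq\G_0$ generated by the stabilisers of the vertices of one chamber, these stabilisers being Singer cycles or their normalisers. Such a group is described by finitely many local relations. We ask whether unitary matrices which almost satisfy these relations must be close to matrices which satisfy them exactly.

Write $\|A\|=(\tr A^*A)^{1/2}$ for the unnormalised Hilbert--Schmidt norm. An \emph{asymptotic representation} of a countable group $\G$ is a sequence of maps $\pi_k:\G\to U(n_k)$ such that
\[ \|\pi_k(gh)-\pi_k(g)\pi_k(h)\|^2=o(n_k)\quad\text{for all } g,h\in\G. \]
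The group $\G$ is \emph{flexibly Hilbert--Schmidt stable} if for every such sequence there are homomorphisms $\rho_k:\G\to U(N_k)$ and isometries $U_k:\C^{n_k}\to\C^{N_k}$ such that $N_k/n_k\to1$ and
\[ \|\pi_k(g)-U_k^*\rho_k(g)U_k\|^2=o(n_k)\quad\text{for all } g\in\G. \]
It is \emph{hyperlinear} if it has an asymptotic representation with $\liminf\|\pi_k(g)-1\|^2/n_k>0$ for all $g\neq1$. Equivalently, its von Neumann algebra is Connes embeddable. Sofic groups are hyperlinear.

Becker and Lubotzky \cite{BL} showed that an infinite hyperlinear group with property~(T) is never stable if one insists that $N_k=n_k$, and they proposed the flexible notion for this reason. Ioana, Spaas and Wiersma \cite{ISW} found cohomological obstructions to flexible stability. On the positive side, De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT} used Garland's vanishing theorem \cite{Ga} to prove stability of many lattices when the errors are $o(1)$ rather than $o(n_k)$; see also \cite{BLSW,Mar}. Their method needs a submultiplicative norm, and does not apply to errors of size $o(n_k)$. Several papers derive the existence of non-hyperlinear or non-sofic groups from the \emph{assumption} that some higher rank lattice is flexibly stable, in matrices or in permutations \cite{BB,Do,GT}.

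Our main results are as follows.

\begin{theorem}\label{t:stable}
There is an absolute constant $d_0$ with the following property. If $d\geq d_0$, then every group acting geometrically on a thick, locally finite building of type $\tilde{A}_{d-1}$ is flexibly Hilbert--Schmidt stable.
\end{theorem}

\noindent There is no condition on $q$, on the characteristic, or on torsion. In particular, for $d\geq d_0$ the Cartwright--Steger lattices and the lattices $\G_0'$ and $\G_0$ of \cite{CRT} are flexibly stable. We know of no earlier example of an infinite, residually finite group with property~(T) which is flexibly Hilbert--Schmidt stable.

Since the action may have a finite kernel, Theorem~\ref{t:stable} also applies to finite central extensions of lattices. Let $\SU_d(\Z[i,1/5])$ be the special unitary group of the form $\sum x_j\bar x_j$. It is a cocompact lattice in $\SL_d(\Q_5)$. Let $\tG_d$ be its preimage in the four-fold metaplectic cover of $\SL_d(\Q_5)$.

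\begin{theorem}\label{t:hyperlinear}
For $d\geq d_0$, the finitely presented group $\tG_d$ is not hyperlinear.
\end{theorem}

\noindent Thus $\tG_d$ is not sofic, and its von Neumann algebra is a counterexample to the Connes embedding problem. That problem was first answered negatively in \cite{MIP}, by an argument from complexity theory which does not produce a group. Non-sofic groups have been constructed very recently; see \cite{ST} and its references. We know of no earlier non-hyperlinear group, but this subject is moving quickly and we make no claim of priority for their existence alone.

Theorem~\ref{t:stable} follows from a quantitative statement, Theorem~\ref{t:flat} below. It says that an equivariant connection on $\Delta$ lies within distance $C\Phi$ of a flat one, where $\Phi$ is its mean square curvature and $C$ is absolute. To correct a connection, we replace the fibre at a vertex $v$ by the space of almost parallel sections over the link of $v$. Adjacent fibres are compared by restricting sections to the link of the edge. This operation divides $\Phi$ by a large constant, and we iterate it.

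In Section~\ref{s:prelim} we establish the two properties of links that we use. We study almost parallel sections in Section~\ref{s:links}, and prove Theorem~\ref{t:flat} in Section~\ref{s:correction}. Theorems~\ref{t:stable} and~\ref{t:hyperlinear} are proved in Sections~\ref{s:stability} and~\ref{s:deligne}. Finally, in Section~\ref{s:earlier} we relate the argument to earlier work on high-dimensional expanders.

\section{Preliminaries}\label{s:prelim}

From now on $d\geq100$, and $\G$ acts geometrically on $\Delta$. The letter $C$ denotes a positive absolute constant, which may change from line to line.

\subsection{Operators}\label{s:operators}

All Hilbert spaces are finite-dimensional. The operator norm is $\|\cdot\|_\infty$, and $|A|=(A^*A)^{1/2}$. For operators $A,B$ between the same two spaces, Araki and Yamagami \cite{AY} proved that
\begin{equation}\label{e:AY}
\big\||A|-|B|\big\|\leq\sqrt2\,\|A-B\|.
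\end{equation}
We measure the failure of $A$ to be an isometry by $\delta(A):=\||A|-1\|$. Note that $\delta(A)\leq\|A^*A-1\|$.

The \emph{rounding} $\widehat{A}$ is the partial isometry obtained from $A$ by replacing singular values $\geq1/2$ by $1$, and the others by $0$. Rounding commutes with adjoints. For any $B$ composable with $A$,
\begin{equation}\label{e:round}
\|A-\widehat A\|\leq\delta(A),\qquad \|1-\widehat A^*\widehat A\|\leq2\delta(A),\qquad \|B\|\leq\|AB\|+\delta(A)\|B\|_\infty.
\end{equation}

\subsection{Averages on the building}\label{s:averages}

Choose a $\G$--orbit of ordered chambers of $\Delta$ at random, with probability inversely proportional to the order of its stabiliser. The first $k$ vertices form a \emph{random $k$--tuple}. This defines the expectation $\E$ of a $\G$--invariant function on ordered faces. It is unchanged by permuting the vertices.

Given that the first few vertices form a face $\tau$, the others are a random ordering of the remaining vertices of a uniformly random chamber containing $\tau$. We write $\E_{w|\tau}$, $\E_{w,z|\tau}$, and so on, for these conditional averages over the link $L_\tau$. We write $\tau w$ for $\tau\cup\{w\}$. For an operator $A$ depending equivariantly on some vertices of a face, put $\|A\|_\E=(\E\|A\|^2)^{1/2}$.

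Let $f$ be a function from the vertices of $L_\tau$ to a Hilbert space. We write $\bar f=\E_{w|\tau}f(w)$ and $\Var f=\E_{w|\tau}\|f(w)-\bar f\|^2$. Put
\[ \lambda:=5/(d-4). \]

\begin{lemma}[Sampling]\label{l:sampling}
Suppose that $1\leq|\tau|\leq3$. Then:
\begin{enumerate}
\item $\E_{w|\tau}\|\E_{z|\tau w}f(z)-\bar f\|^2\leq\lambda^2\Var f$;
\item if $|\tau|\leq2$, then $\E_{w,w'|\tau}\|\E_{z|\tau ww'}f(z)-\bar f\|^2\leq4\lambda^2\Var f$; and
\item $\Var f\leq\E_{w,z|\tau}\|f(w)-f(z)\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The link $L_\tau$ is a join of flag complexes of vector spaces over $\F_q$, with $m=d-|\tau|$ types of vertex in all. A random chamber consists of independent uniform flags in the factors, and a uniform flag is a Markov chain.

Write $[k]=(q^k-1)/(q-1)$. The averaging operator between the $k$--dimensional and $(k+1)$--dimensional subspaces of $\F_q^r$ has norm at most $q^{-1/2}$ on functions of mean zero. Indeed, the square of this norm is $q[k][r-k-1]/([k+1][r-k])$, by the spectrum of the Grassmann graph \cite[Section~9.3]{BCN}. So the corresponding norm is at most $2^{-j/2}$ for two types at distance $j$ in one factor. It is $0$ for types in different factors.

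Consider the self-adjoint operator $f\mapsto(w\mapsto\E_{z|\tau w}f(z))$. On functions with mean zero on each type, its norm is at most $\frac{2}{m-1}\sum_{j\geq1}2^{-j/2}\leq\lambda$. On functions of mean zero which depend only on the type, it is multiplication by $-1/(m-1)$. This proves (1), and (3) follows since $\lambda\leq1/2$. For (2), apply (1) to $\tau w$ and to $\tau$, and use the triangle inequality.
\end{proof}

\subsection{Cones}\label{s:cones}

Let $L=L_v$ be the link of a vertex. In a \emph{path}, consecutive vertices are adjacent or equal. A \emph{move} replaces a subpath $(x,z)$ by $(x,y,z)$, or conversely, where $\{x,y,z\}$ is a face. These three vertices need not be distinct.

A \emph{cone} consists of a vertex $o$, a path $\gamma_z$ from $o$ to each vertex $z$, and for each ordered edge $(z,z')$ a sequence of moves from the path $(\gamma_z,z')$ to $\gamma_{z'}$. The ordered edges and triangles \emph{used by} $(z,z')$ are those contained in one of these paths, or in the face of one of these moves.

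\begin{lemma}\label{l:cone}
There is a probability distribution on cones in $L$ with the following properties.
\begin{enumerate}
\item The apex $o$ is distributed as a random vertex of $L$.
\item All paths and all sequences of moves have length at most $C$.
\item Let $F\geq0$ be a function on the ordered edges, or on the ordered triangles, of $L$. For a random cone and an independent random edge $(z,z')$, the expected sum of $F$ over the faces used by $(z,z')$ is at most $C$ times the average of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $o$ at random. Independently and uniformly, choose integers
\[ 1\leq a\leq d/40,\qquad d/20\leq a'\leq d/10,\qquad 9d/10\leq b<d. \]
For each $z$ choose a subspace $z^*$ of dimension $a$ which is comparable with $z$. Put $\gamma_z=(o,o^*,y,z^*,z)$, where $y\supset o^*+z^*$ has dimension $a'$.

For an edge $(z,z')$, the paths $(\gamma_z,z')$ and $\gamma_{z'}$ form a loop $(x_j)_{j\in\Z/9}$. Choose $y_j$ of dimension $a$ comparable with both $x_j$ and $x_{j+1}$. Choose $y_j'$ of dimension $a'$ which contains $y_{j-1}+y_j$ and is comparable with $x_j$. If $\dim x_j\geq a'$, this can be done inside $x_j$. Otherwise it can be done because $\dim(x_j+y_{j-1}+y_j)\leq\max(\dim x_j,2a)\leq a'$. Finally choose $c$ of dimension $b$ containing all nine $y_j'$.

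The $45$ possibly degenerate triangles
\[ (x_j,x_{j+1},y_j),\quad(x_j,y_{j-1},y_j'),\quad(x_j,y_j,y_j'),\quad(y_{j-1},y_j',c),\quad(y_j,y_j',c) \]
form a disc which fills the loop. This gives a bounded sequence of moves.

Now translate the whole cone by a uniformly random element of $\GL_d(q)$. Each face used by $(z,z')$ then becomes uniformly distributed among the flags with its dimensions. These dimensions belong to the list $\dim o,\dim z,\dim z',a,a',b$. A given set of $k\leq 3$ dimensions is contained in this list with probability at most $Cd^{-k}$. Since boundedly many faces are used, (3) follows.
\end{proof}

\subsection{Connections}\label{s:connections}

A \emph{connection} $\sigma$ consists of the following data:
\begin{itemize}
\item a Hilbert space $H_v$ for each vertex $v$ of $\Delta$, with an action of $\G$ by unitary maps $g:H_v\to H_{gv}$; and
\item a $\G$--equivariant family of partial isometries $\sigma_{wv}:H_v\to H_w$, for $v$ and $w$ adjacent, with $\sigma_{vw}=\sigma_{wv}^*$.
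\end{itemize}
We put $\sigma_{vv}=1$, and write $\sigma_\gamma$ for the product along a path $\gamma$. The \emph{defect} of $\sigma$ is
\[ \Phi=\Phi(\sigma):=\|\sigma_{zw}\sigma_{wv}-\sigma_{zv}\|_\E^2+\|1-\sigma_{vw}\sigma_{wv}\|_\E^2, \]
and $\sigma$ is \emph{flat} if $\Phi=0$.

Let $\sigma'$ be a second connection, with fibres $H_v'$. We write $\operatorname{dist}(\sigma,\sigma')\leq\varepsilon$ if there is an equivariant family of contractions $J_v:H_v\to H_v'$ such that each of
\begin{equation}\label{e:dist}
\E\tr(1-J_v^*J_v),\qquad\E\tr(1-J_vJ_v^*),\qquad\|J_w\sigma_{wv}-\sigma'_{wv}J_v\|_\E^2
\end{equation}
is at most $\varepsilon$.

\begin{theorem}\label{t:flat}
There are absolute constants $d_0$ and $C$ such that, if $d\geq d_0$, then for every connection $\sigma$ there is a flat connection $\sigma'$ with $\operatorname{dist}(\sigma,\sigma')\leq C\Phi(\sigma)$.
\end{theorem}

\section{Almost parallel sections over links}\label{s:links}

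Fix a connection $\sigma$. For a face $\tau$ with $1\leq|\tau|\leq3$, let $\cH_\tau$ be the space of families $(\xi_w)_{w\in L_\tau}$ with $\xi_w\in H_w$, with squared norm $\E_{w|\tau}\|\xi_w\|^2$. Define a self-adjoint contraction $T_\tau$ of $\cH_\tau$ by
\[ (T_\tau\xi)_w=\E_{z|\tau w}\,\sigma_{wz}\xi_z. \]
An operator $s$ from a Hilbert space to $\cH_\tau$ is the same as a family of operators $s_w$ into $H_w$, and $\|s\|^2=\E_{w|\tau}\|s_w\|^2$. Its \emph{energy} is
\[ \cD(s):=\E_{w,z|\tau}\|\sigma_{zw}s_w-s_z\|^2. \]
Expanding the squares gives
\begin{equation}\label{e:energy}
2\tr s^*(1-T_\tau)s=\cD(s)+\E_{w,z|\tau}\|(1-\sigma_{wz}\sigma_{zw})s_w\|^2.
\end{equation}
Since $(1-\sigma_{wz}\sigma_{zw})\sigma_{wz}=0$, the last term is at most $\cD(s)$. Hence
\begin{equation}\label{e:energy2}
\tfrac12\cD(s)\leq\tr s^*(1-T_\tau)s\leq\cD(s).
\end{equation}

\subsection{Transport along cones}

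Fix a vertex $v$. For a family $g=(g_w)_{w\in L_v}$ with $g_w\in\operatorname{End}(H_w)$, define $N_v(g)\geq0$ by
\begin{multline*}
N_v(g)^2=\E_{w,z,z'|v}\Big(\|\sigma_{zw}g_w-g_z\sigma_{zw}\|^2+\|(1-\sigma_{wz}\sigma_{zw})g_w\|^2\\
+\|(\sigma_{z'z}\sigma_{zw}-\sigma_{z'w})g_w\|^2\Big).
\end{multline*}
Put $\Phi_v=N_v(1)^2$. By symmetry of the random tuple, $\E\Phi_v=\Phi$.

\begin{lemma}\label{l:transport}
Choose a random cone in $L_v$, and define $s:H_o\to\cH_v$ by $s_z=\sigma_{\gamma_z}g_o$. Then each of
\[ \E_{z|v}\|s_z-g_z\sigma_{\gamma_z}\|^2,\qquad\E_{z|v}\|g_o-\sigma_{\gamma_z}^*s_z\|^2,\qquad\cD(s) \]
has expectation at most $CN_v(g)^2$.
\end{lemma}

\begin{proof}
For a path $\gamma$ from $o$ to $x$, the norm $\|\sigma_\gamma g_o-g_x\sigma_\gamma\|$ is at most the sum of $\|\sigma_{zw}g_w-g_z\sigma_{zw}\|$ over the edges $(w,z)$ of $\gamma$.

Suppose that a move replaces $(x,z)$ by $(x,y,z)$ after an initial segment $\gamma$. It changes the transport of $g_o$ by an operator of norm at most
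\[ \|(\sigma_{zy}\sigma_{yx}-\sigma_{zx})g_x\|+2\|\sigma_\gamma g_o-g_x\sigma_\gamma\|. \]
The first summand is zero, or is a term of the second or third kind in $N_v(g)$.

The path $(\gamma_z,z')$ is carried to $\gamma_{z'}$ by boundedly many moves. Also $\gamma_z$ followed by its reverse is contracted by four moves along its own edges. So each of the three integrands is bounded by $C$ times a sum of terms of $N_v(g)^2$ over faces used by $(z,z')$. Now apply Lemma~\ref{l:cone}.
\end{proof}

\subsection{The space of sections of low energy}

Let $V_v\subseteq\cH_v$ be the span of the eigenvectors of $T_v$ with eigenvalue at least $15/16$. Let $S=S^v:V_v\to\cH_v$ be the inclusion, and let $\Lambda_v$ be the restriction of $T_v$ to $V_v$. Thus
\[ T_vS=S\Lambda_v\qquad\text{and}\qquad\E_{w|v}S_w^*S_w=1. \]
Put $m_v=\E_{w|v}\dim H_w$. We first show that the evaluation maps $S_w:V_v\to H_w$ are unitary up to an error of order $\Phi_v$.

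\begin{lemma}\label{l:low}
Each of $\tr(1-\Lambda_v)$, $\cD(S)$, $|\dim V_v-m_v|$, $\E_{w|v}\delta(S_w)^2$ and $\E_{w|v}\delta(S_w^*)^2$ is at most $C\Phi_v$.
\end{lemma}

\begin{proof}
Put $\ell=\tr(1-\Lambda_v)$. Apply \eqref{e:AY} to the operators $(\sigma_{zw}S_w,(1-\sigma_{wz}\sigma_{zw})S_w)$ and $(S_z,0)$ from $V_v$ to $H_z\oplus H_w$. Their absolute values are $|S_w|$ and $|S_z|$. By \eqref{e:energy} and Lemma~\ref{l:sampling}(3), the function $w\mapsto|S_w|$ has variance at most $4\ell$.

Its mean $a$ satisfies $0\leq a\leq1$, because $a^2\leq\E_{w|v}|S_w|^2=1$. Therefore
\[ \E_{w|v}\delta(S_w)^2=2\tr(1-a)\leq2\tr(1-a^2)\leq8\ell. \]
The kernel of $S_w$ has dimension at least $\dim V_v-\dim H_w$. Hence $\dim V_v-m_v\leq8\ell$.

Now take $g=1$ in Lemma~\ref{l:transport}, so that $s$ is a contraction. The number $\tr(1-s_z^*s_z)$ is at most the sum, over the edges $(x,y)$ of $\gamma_z$, of
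\[ \tr(1-\sigma_{xy}\sigma_{yx})=\|1-\sigma_{xy}\sigma_{yx}\|^2. \]
So $\|s\|^2$ has expectation at least $m_v-C\Phi_v$. Since $s$ is a contraction,
\[ \tfrac1{16}\dim V_v-\ell=\tr\big(T_v-\tfrac{15}{16}\big)_+\geq\tr s^*\big(T_v-\tfrac{15}{16}\big)s\geq\tfrac1{16}\|s\|^2-\cD(s). \]
Averaging over cones, we obtain
\[ \ell\leq\tfrac1{16}(\dim V_v-m_v)+C\Phi_v\leq\tfrac12\ell+C\Phi_v. \]
This bounds $\ell$ and $|\dim V_v-m_v|$. The remaining claims follow from \eqref{e:energy2} and the identity $\delta(S_w^*)^2=\delta(S_w)^2+\dim H_w-\dim V_v$.
\end{proof}

We will need to multiply errors by the maps $S_w$, which are not uniformly bounded. For $M\geq2$, define the \emph{tail} $X^M$ by
\[ X^M_w=S_w\,\mathbf{1}_{(M,\infty)}(|S_w|). \]
Then $\|S_w-X^M_w\|_\infty\leq M$.

\begin{lemma}\label{l:tail}
For $M\geq2$ we have $\|X^M\|^2\leq C(M^{-1}+\lambda)^6\Phi_v$.
\end{lemma}

\begin{proof}
Since $t\leq2(t-1)$ for $t\geq2$, Lemma~\ref{l:low} gives $\|X^M\|^2\leq C\Phi_v$. It therefore suffices to prove the inequality
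\begin{equation}\label{e:tail}
\|X^{4M}\|^2\leq16(M^{-1}+\lambda)\|X^M\|^2
\end{equation}
and to apply it six times.

Write $X=X^M$. H\"older's inequality for Schatten norms gives
\[ |\tr(X_{z'}^*\sigma_{z'w}\sigma_{wz}X_z)|\leq\big\||X_z||X_{z'}|\big\|_1\leq\big(\|X_z\|\,\|X_{z'}\|\,\tr(|X_z||X_{z'}|)\big)^{1/2}. \]
Average over $w\in L_v$ and over independent $z,z'\in L_{vw}$. By Cauchy--Schwarz and Lemma~\ref{l:sampling}(1),
\[ \|T_vX\|^2\leq\|X\|\Big(\E_{w|v}\big\|\E_{z|vw}|X_z|\big\|^2\Big)^{1/2}\leq\|X\|\big(\|b\|+\lambda\|X\|\big), \]
where $b=\E_{z|v}|X_z|$. Now $|X_z|\leq|X_z|^2/M\leq|S_z|^2/M$. Hence $b\leq1/M$ and $\tr b\leq\|X\|^2/M$, so that $\|b\|\leq\|X\|/M$. We conclude that $\|T_vX\|^2\leq(M^{-1}+\lambda)\|X\|^2$.

Finally, $S=B+Y$, where $B=T_v(S-X)\Lambda_v^{-1}$ and $Y=T_vX\Lambda_v^{-1}$. Here $\|B_w\|_\infty\leq2M$ and $\|Y\|\leq2\|T_vX\|$. With $p=\mathbf{1}_{(4M,\infty)}(|S_w|)$ we have
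\[ \|S_wp\|\leq2M\|p\|+\|Y_w\|\leq\tfrac12\|S_wp\|+\|Y_w\|. \]
Thus $\|X^{4M}\|\leq2\|Y\|$, which gives \eqref{e:tail}.
\end{proof}

\subsection{Restriction to smaller links}

For a face $\tau$ containing $v$, let $R^v_\tau:V_v\to\cH_\tau$ be the restriction map, given by $(R^v_\tau)_w=S^v_w$. The errors in the next lemma are much smaller than $\Phi$.

\begin{lemma}\label{l:restriction}
For a random edge or triangle $\tau$ containing $v$, we have $\E\,\delta(R^v_\tau)^2\leq C\lambda\Phi$. For a random edge,
\[ \|T_{uv}R^v_{uv}-R^v_{uv}\Lambda_v\|_\E^2\leq C\lambda^2\Phi. \]
\end{lemma}

\begin{proof}
Take $M=\lambda^{-1/2}$ and $X=X^M$, so that $\|X\|^2\leq C\lambda^3\Phi_v$. Put $G_w=|S_w-X_w|^2$. Then $\|G_w-1\|\leq(M+1)\delta(S_w)$, and so $\Var G\leq CM^2\Phi_v$. Also $1-\bar G=\E_{w|v}|X_w|^2$ lies between $0$ and $1$, so $\|1-\bar G\|^2\leq\|X\|^2$.

Let $R'$ be the restriction of $S-X$ to $L_\tau$. Then $|R'|^2=\E_{w|\tau}G_w$, and Lemma~\ref{l:sampling} gives
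\[ \E\,\delta(R')^2\leq\big\||R'|^2-1\big\|_\E^2\leq C(\lambda^2M^2+\lambda^3)\Phi. \]
Since $\|R^v_\tau-R'\|_\E^2=\E\|X\|^2$, the first claim follows from \eqref{e:AY}.

The value of $T_{uv}R^v_{uv}-R^v_{uv}\Lambda_v$ at $w$ is
\[ \E_{z|uvw}\,\sigma_{wz}S_z-\E_{z|vw}\,\sigma_{wz}S_z. \]
The function $z\mapsto\sigma_{wz}S_z$ on $L_{vw}$ has variance at most $\E_{z|vw}\|\sigma_{wz}S_z-S_w\|^2$. So by Lemma~\ref{l:sampling}(1), the mean square is at most $\lambda^2\E\,\cD(S^v)\leq C\lambda^2\Phi$.
\end{proof}

\section{Correction of connections}\label{s:correction}

Fix a large number $M\geq2$, to be chosen in Section~\ref{s:new}, and assume that
\[ \lambda\leq M^{-20}. \]
Until $M$ has been chosen, the constants $C$ and those implied by $O(\cdot)$ do not depend on it.

For an edge $uv$, let $Q_u:V_u\to\cH_{uv}$ and $Q_v:V_v\to\cH_{uv}$ be the roundings of $R^u_{uv}$ and $R^v_{uv}$. Put
\[ W_{vu}=Q_v^*Q_u:V_u\to V_v. \]
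This is a contraction, and $W_{uv}=W_{vu}^*$. Write $A\approx B$ if $\|A-B\|_\E^2\leq C\lambda\Phi$. By Lemma~\ref{l:restriction} and \eqref{e:round},
\begin{equation}\label{e:Q}
Q_v\approx R^v_{uv},\qquad Q_v^*Q_v\approx1,\qquad T_{uv}Q_v\approx Q_v\Lambda_v,
\end{equation}
and likewise for $u$. Since $T_{uv}$ is self-adjoint, it follows that
\begin{equation}\label{e:W}
\Lambda_vW_{vu}\approx Q_v^*T_{uv}Q_u\approx W_{vu}\Lambda_u.
\end{equation}

\subsection{Choice of a threshold}

Put $\beta=M^{-6}$. For $t\in[\beta/2,\beta]$, let $p_v=\mathbf{1}_{[0,t]}(1-\Lambda_v)$, a projection on $V_v$. The same $t$ is used at every vertex.

\begin{lemma}\label{l:threshold}
For some $t$ we have $\|p_vW_{vu}-W_{vu}p_u\|_\E^2\leq C\Phi/M$.
\end{lemma}

\begin{proof}
Diagonalise $1-\Lambda_v$ and $1-\Lambda_u$, with eigenvalues $a_i$ and $b_j$. Let $(W_{ij})$ be the matrix of $W_{vu}$ in these bases. Let $I$ be the set of pairs with $\max(a_i,b_j)\geq\beta/2$. If $t$ is chosen uniformly, the expectation of $\|p_vW_{vu}-W_{vu}p_u\|^2$ is at most
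\[ \frac2\beta\sum_{(i,j)\in I}|W_{ij}|^2|a_i-b_j|\leq\frac2\beta\,\|\Lambda_vW_{vu}-W_{vu}\Lambda_u\|\Big(\sum_{(i,j)\in I}|W_{ij}|^2\Big)^{1/2}. \]
As $W_{vu}$ is a contraction, the last sum is at most the number of eigenvalues $a_i$ or $b_j$ which are $\geq\beta/2$. By Lemma~\ref{l:low} this number is at most $C(\Phi_u+\Phi_v)/\beta$. Averaging over edges and using \eqref{e:W}, we get the bound $C\beta^{-3/2}\lambda^{1/2}\Phi\leq C\Phi/M$.
\end{proof}

We fix such a $t$.

\subsection{Comparison of adjacent vertices}

The next proposition is the central step. It says that a section of very low energy over $L_u$, once restricted to $L_{uv}$, almost extends to a section in $V_v$.

\begin{prop}\label{p:extend}
If $M$ exceeds an absolute constant, then
\[ \|Q_up_u-Q_vW_{vu}p_u\|_\E^2\leq C\Phi/M. \]
\end{prop}

\begin{proof}
Let $Z=Z^{uv}=(1-Q_vQ_v^*)Q_up_u$ be the operator in question. Put
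\[ \zeta=\|Z\|_\E\qquad\text{and}\qquad e=M^{-3}(\Phi+\zeta^2)^{1/2}. \]
We have $\|Z\|_\infty\leq1$, $Z=Zp_u$ and $Q_v^*Z=0$. By \eqref{e:Q} and \eqref{e:W}, $T_{uv}Z\approx Z\Lambda_u$. Hence \eqref{e:energy2} gives
\[ \E\,\cD(Z)\leq2\beta\zeta^2+C\zeta(\lambda\Phi)^{1/2}=O(e^2). \]

Let $\tS^v$ be $S^v$ minus its tail $X^M$, and define $\tS^u$ in the same way. For $w\in L_{uv}$ put
\[ \tZ_w=\tZ^{uv}_w=\tS^u_wp_u-\tS^v_wW_{vu}p_u. \]
Then $\|\tS^v_w\|_\infty\leq M$ and $\|\tZ_w\|_\infty\leq2M$. By Lemma~\ref{l:tail} and \eqref{e:Q},
\begin{equation}\label{e:Z}
\|S^v-\tS^v\|_\E=O(e),\qquad\|Z-\tZ\|_\E=O(e),\qquad\E\,\cD(\tZ)=O(e^2).
\end{equation}
From now on $S=S^v$ and $\tS=\tS^v$.

\medskip\noindent\emph{Step 1. The operators $F_w=\tS_w^*\tZ_w$, for $w\in L_{uv}$, satisfy $\|F_w\|_\E=O(Me)$.}

Let $\tR$ be the restriction of $\tS$ to $L_{uv}$. Since $Q_v^*Z=0$, the mean of $F$ over $L_{uv}$ is
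\[ \bar F=\tR^*\tZ=\tR^*(\tZ-Z)+(\tR-Q_v)^*Z. \]
So $\|\bar F\|_\E=O(Me)$.

By Lemma~\ref{l:restriction} and \eqref{e:Z}, $\tS_w\Lambda_v=\E_{z|uvw}\sigma_{wz}\tS_z+O(e)$, where errors are measured in $\|\cdot\|_\E$. Take adjoints and multiply by $\tZ_w$. This gives
\[ \Lambda_vF_w=\E_{z|uvw}\,\tS_z^*\sigma_{zw}\tZ_w+O(Me)=\E_{z|uvw}F_z+O(Me). \]
By Lemma~\ref{l:sampling}(1) we get $\frac{15}{16}\|F_w\|_\E\leq\lambda\|F_w\|_\E+O(Me)$, as required.

\medskip\noindent\emph{Step 2. For $w\in L_v$ put $g_w=\E_{u|vw}\,\tZ^{uv}_w(\tZ^{uv}_w)^*$. Then $\E N_v(g)^2=O(M^2e^2)$.}

We apply Lemma~\ref{l:sampling} in $L_{vw}$. It allows us to replace the average over $u\in L_{vw}$ by the average over $u\in L_{vwz}$, or over $u\in L_{vwzz'}$, at a cost of at most $4\lambda M\|\tZ\|_\E=O(Me)$. We treat $g_z$ in the same way.

By convexity of the norm, it now suffices to bound the three terms of $N_v$ with $\tZ_w\tZ_w^*$ in place of $g_w$, for $u,v,w,z,z'$ a random $5$--tuple. We have
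\begin{align*}
\sigma_{zw}\tZ_w\tZ_w^*-\tZ_z\tZ_z^*\sigma_{zw}&=(\sigma_{zw}\tZ_w-\tZ_z)\tZ_w^*+\tZ_z(\tZ_w-\sigma_{wz}\tZ_z)^*,\\
(1-\sigma_{wz}\sigma_{zw})\tZ_w&=(1-\sigma_{wz}\sigma_{zw})(\tZ_w-\sigma_{wz}\tZ_z),\\
(\sigma_{z'z}\sigma_{zw}-\sigma_{z'w})\tZ_w&=\sigma_{z'z}(\sigma_{zw}\tZ_w-\tZ_z)+(\sigma_{z'z}\tZ_z-\tZ_{z'})\\
&\qquad+(\tZ_{z'}-\sigma_{z'w}\tZ_w).
\end{align*}
Each difference such as $\sigma_{zw}\tZ_w-\tZ_z$ is $O(e)$ by \eqref{e:Z}, and $\|\tZ_w\|_\infty\leq2M$. The claim follows.

\medskip\noindent\emph{Step 3. We have $\|g_w\|_\E=O(M^2e)$.}

Let $s$ be the transport of $g$ along a random cone in $L_v$, as in Lemma~\ref{l:transport}. In this step $\|\cdot\|_\E$ includes the average over cones. The apex is a random vertex of $L_v$, so that lemma and Step~2 give $\|g_w\|_\E\leq\|s\|_\E+O(Me)$.

On the orthogonal complement of $V_v$ we have $1-T_v\geq1/16$. Therefore
\[ \|s\|_\E\leq\|S^*s\|_\E+4(\E\,\cD(s))^{1/2}\leq\|S_z^*s_z\|_\E+O(Me), \]
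where we have used $S^*s=\E_{z|v}S_z^*s_z$. Now
\[ S_z^*s_z=(S_z-\tS_z)^*s_z+\tS_z^*(s_z-g_z\sigma_{\gamma_z})+\big(\E_{u|vz}F_z\tZ_z^*\big)\sigma_{\gamma_z}. \]
The first term is $O(M^2e)$ by \eqref{e:Z}, since $\|s_z\|_\infty\leq4M^2$. The second is $O(M^2e)$ by Lemma~\ref{l:transport} and Step~2. The third is $O(M^2e)$ by Step~1.

\medskip\noindent\emph{Step 4. Conclusion.}

For $w\in L_v$, let $P_w$ be the spectral projection of $\tS_w\tS_w^*$ for the interval $[0,1/4)$. Its rank counts the eigenvalues of $|S_w^*|$ which are less than $1/2$ or greater than $M$. So $\E\tr P_w\leq C\Phi$, by Lemma~\ref{l:low}.

Now $\|(1-P_w)\tZ_w\|\leq2\|F_w\|$, and $P_w$ does not depend on $u$. Hence
\[ \|\tZ\|_\E^2\leq4\|F_w\|_\E^2+\E\tr(P_wg_w)\leq CM^2e^2+C\Phi^{1/2}M^2e. \]
By the definition of $e$ and by \eqref{e:Z}, this gives $\zeta^2\leq CM^{-1}(\Phi+\zeta^2)$. The proposition follows once $M\geq2C$.
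\end{proof}

\subsection{The new connection}\label{s:new}

Put $H_v'=p_vV_v$. Let $B_{vu}:H_u'\to H_v'$ be the compression of $W_{vu}$, and let $\sigma'_{vu}$ be its rounding. Every construction so far has been canonical, and hence $\G$--equivariant. Also $B_{uv}=B_{vu}^*$. So $\sigma'$ is a connection. From now on we regard $R^v_\tau$ as defined on $H_v'$.

\begin{prop}\label{p:step}
For a suitable absolute constant $M$, we have $\Phi(\sigma')\leq\Phi/4$ and $\operatorname{dist}(\sigma,\sigma')\leq C\Phi$.
\end{prop}

\begin{proof}
Write $A\sim B$ if $\|A-B\|_\E^2\leq C\Phi/M$. By Lemma~\ref{l:threshold} and Proposition~\ref{p:extend}, we have $Q_u\sim Q_vB_{vu}$ on $H_u'$. Multiplying by $p_uQ_u^*$ and using \eqref{e:Q} gives $1\sim B_{vu}^*B_{vu}$. It follows from \eqref{e:round} that
\begin{equation}\label{e:new}
\sigma'_{uv}\sigma'_{vu}\sim1\qquad\text{and}\qquad R^u_{uv}\sim R^v_{uv}\sigma'_{vu}.
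\end{equation}

Restricting an operator from $L_{uv}$ to $L_{uvw}$, for random $w$, preserves its mean square. So for a random triangle $\tau=uvw$,
\[ R^w_\tau\sigma'_{wv}\sigma'_{vu}\sim R^v_\tau\sigma'_{vu}\sim R^u_\tau\sim R^w_\tau\sigma'_{wu}. \]
By Lemma~\ref{l:restriction} and the last inequality of \eqref{e:round}, we may cancel $R^w_\tau$. Thus $\Phi(\sigma')\leq C\Phi/M$. We now fix $M$ so that this is at most $\Phi/4$. From here on $M$ and $\beta$ are absolute constants, and $\sim$ allows a mean square error of $C\Phi$.

Define a contraction $I^v:H_v\to\cH_v$ by $I^v_w=\sigma_{wv}$. By the definition of the defect, $\E\,\cD(I^v)\leq\Phi$ and $\E\tr(1-(I^v)^*I^v)\leq\Phi$. Let $J_v:H_v\to H_v'$ be $I^v$ followed by the orthogonal projection onto $H_v'$.

On the orthogonal complement of $H_v'$ in $\cH_v$ we have $1-T_v\geq\beta/2$. Hence $I^v\sim S^vJ_v$, and $\E\tr(1-J_v^*J_v)\leq C\Phi$. Next,
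\[ \tr(1-J_vJ_v^*)=\tr(1-J_v^*J_v)+\dim H_v'-\dim H_v. \]
By Lemma~\ref{l:low}, $\E\dim H_v'\leq\E m_v+C\Phi=\E\dim H_v+C\Phi$. This bounds the second quantity in \eqref{e:dist}.

Finally, as operators into $\cH_{uv}$,
\[ R^v_{uv}\sigma'_{vu}J_u\sim R^u_{uv}J_u\sim I^u|_{L_{uv}}\sim I^v|_{L_{uv}}\,\sigma_{vu}\sim R^v_{uv}J_v\sigma_{vu}. \]
Cancelling $R^v_{uv}$ as before bounds the third quantity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
Choose $d_0\geq100$ with $5/(d_0-4)\leq M^{-20}$. Iterating Proposition~\ref{p:step} gives connections $\sigma^{(k)}$, with $\sigma^{(0)}=\sigma$, such that
\[ \Phi(\sigma^{(k)})\leq4^{-k}\Phi\qquad\text{and}\qquad\operatorname{dist}(\sigma^{(k)},\sigma^{(k+1)})\leq C4^{-k}\Phi. \]
Under composition of contractions, the first two quantities in \eqref{e:dist} are subadditive, and so is the square root of the third. Hence $\operatorname{dist}(\sigma,\sigma^{(k)})\leq C\Phi$ for all $k$.

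There are finitely many orbits of vertices, so the fibres of the $\sigma^{(k)}$ have bounded dimension. The vertex stabilisers are finite, so after passing to a subsequence we may identify these fibres equivariantly. By compactness, we may assume that the connections and the comparison maps converge. The limit is the required flat connection.
\end{proof}

\section{Stability of lattices}\label{s:stability}

We now prove Theorem~\ref{t:stable}. Let $\pi=\pi_k$ be an asymptotic representation of $\G$, of dimension $n=n_k$. In this section, $A\sim B$ means that $\|A-B\|^2=o(n)$ as $k\to\infty$, for each fixed choice of the vertices and group elements involved. Replace $\pi(g)$ by $\frac12(\pi(g)+\pi(g^{-1})^*)$. This changes $\pi$ only up to $\sim$, and now $\pi(g)$ is a contraction with $\pi(g^{-1})=\pi(g)^*$.

Choose a representative of each orbit of vertices. For a vertex $v$, let $C_v$ be the finite set of elements of $\G$ which take the representative of its orbit to $v$. Let $E_v=\ell^2(C_v,\C^n)$, with normalised counting measure. Left translation by $h\in\G$ maps $E_v$ unitarily onto $E_{hv}$. For $v$ and $w$ equal or adjacent, define contractions $A_{wv}:E_v\to E_w$ and $F_v:\C^n\to E_v$ by
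\[ (A_{wv}f)(h)=\frac1{|C_v|}\sum_{g\in C_v}\pi(h^{-1}g)f(g),\qquad(F_v\xi)(g)=\pi(g^{-1})\xi. \]
The family $A_{wv}$ is exactly equivariant, and $A_{vw}=A_{wv}^*$. Moreover
\[ F_v^*F_v\sim1,\qquad A_{wv}\sim F_wF_v^*,\qquad hF_v\sim F_{hv}\pi(h). \]

In particular $A_{vv}^2\sim A_{vv}$. So the spectral projection $q_v=\mathbf{1}_{[1/2,1]}(A_{vv})$ satisfies $q_v\sim F_vF_v^*$. Let $H_v=q_vE_v$, and let $G_v=q_vF_v:\C^n\to H_v$. Let $\sigma_{wv}$ be the rounding of the compression of $A_{wv}$ to a map $H_v\to H_w$. Then $\sigma$ is a connection, and
\[ G_v^*G_v\sim1,\qquad G_vG_v^*\sim1,\qquad\sigma_{wv}\sim G_wG_v^*,\qquad hG_v\sim G_{hv}\pi(h). \]
There are finitely many orbits of faces, so $\Phi(\sigma)=o(n)$.

Let $\sigma'$ and $J_v$ be given by Theorem~\ref{t:flat}, and put $U_v=J_vG_v$. Every orbit of vertices or edges has positive weight in $\E$. Hence
\[ U_v^*U_v\sim1,\qquad U_vU_v^*\sim1,\qquad\sigma'_{wv}U_v\sim U_w,\qquad hU_v\sim U_{hv}\pi(h). \]

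Since $\Delta$ is simply connected and $\sigma'$ is flat, transport by $\sigma'$ is unitary and depends only on the endpoints of the path. Fix a vertex $v$. Let $\rho(h)$ be the map $h:H_v'\to H_{hv}'$, followed by transport back to $v$. Then $\rho$ is a unitary representation of $\G$ on $H_v'$, and $\rho(h)U_v\sim U_v\pi(h)$.

Finally, $\dim H_v'=n+o(n)$. After adding $o(n)$ trivial summands to $\rho$, we can replace $U_v$ by an isometry $U\sim U_v$. Then $U^*\rho(h)U\sim\pi(h)$ for every $h$. This proves Theorem~\ref{t:stable}. \qed

\section{A group which is not hyperlinear}\label{s:deligne}

Let $\mathbf{G}$ be the special unitary group over $\Q$ of the form $\sum_{j=1}^dx_j\bar x_j$ on $\Q(i)^d$. Then $\mathbf{G}(\mathbb{R})$ is compact and $\mathbf{G}(\Q_5)\cong\SL_d(\Q_5)$. So $\G_d=\mathbf{G}(\Z[1/5])$ is a cocompact lattice in $\SL_d(\Q_5)$. Put $\Sigma=\{\infty,5\}$. We use three known results, all discussed in the survey \cite{PR2}.

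\begin{enumerate}
\item (Moore, Matsumoto \cite{Ma}.) The metaplectic cover is a topological central extension $\widetilde{G}_5$ of $\SL_d(\Q_5)$ by the group $\mu_4$ of roots of unity of $\Q_5$. Its class in $H^2(\SL_d(\Q_5),\mathbb{R}/\Z)$ has order $4$.
\item (Prasad--Rapinchuk \cite{PR1}; see \cite[Theorem~3]{PR2}.) The classes in $H^2(\mathbf{G}(\mathbb{A}_f),\mathbb{R}/\Z)$ which split over $\mathbf{G}(\Q)$ form a group of order at most $2$, the number of roots of unity in $\Q$. Here $\mathbb{A}_f$ is the ring of finite ad\`eles.
\item For $d\geq4$, the group $\G_d$ has the congruence subgroup property. That is, the $\Sigma$--arithmetic completion of $\mathbf{G}(\Q)$ is the group $\mathbf{G}(\mathbb{A}_\Sigma)$ of ad\`elic points away from $\Sigma$. Centrality of the congruence kernel is due to Rapinchuk \cite{Ra} and Tomanov \cite{To}. Its triviality then follows from \cite[Theorems~2 and~3]{PR2} and the description of normal subgroups in \cite[Chapter~9]{PlR}.
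\end{enumerate}

The next lemma is Deligne's argument \cite{De}, in the $p$--adic form used in \cite{DGLT}. We include the proof for completeness.

\begin{lemma}\label{l:deligne}
The group $\tG_d$ is not residually finite.
\end{lemma}

\begin{proof}
Suppose that it is. The preimage $\widetilde{G}_\Q$ of $\mathbf{G}(\Q)$ in $\widetilde{G}_5$ commensurates $\tG_d$. So we may complete it with respect to the finite index subgroups of $\tG_d$. By (3) and residual finiteness, the completion $\widehat{G}$ is a central extension of $\mathbf{G}(\mathbb{A}_\Sigma)$ by $\mu_4$.

The quotient of $\widetilde{G}_5\times\widehat{G}$ by the diagonal copy of $\mu_4$ is then a central extension of $\mathbf{G}(\mathbb{A}_f)$ by $\mu_4$. The diagonal map from $\widetilde{G}_\Q$ splits it over $\mathbf{G}(\Q)$. By (1), its restriction to $\mathbf{G}(\Q_5)$ has order $4$. This contradicts (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hyperlinear}]
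The group $\tG_d$ acts geometrically on the building of $\SL_d(\Q_5)$. So it is finitely presented, and by Theorem~\ref{t:stable} it is flexibly Hilbert--Schmidt stable.

Suppose that it is hyperlinear. Then stability shows that each non-trivial element survives in some finite-dimensional unitary representation. Finitely generated linear groups are residually finite, by Malcev's theorem. Hence $\tG_d$ is residually finite, contrary to Lemma~\ref{l:deligne}.
\end{proof}

\section{Relationship with work on high-dimensional expanders}\label{s:earlier}

Theorem~\ref{t:flat} is an operator-valued analogue of cosystolic expansion in degree one. That property was proved for abelian coefficients by Kaufman, Kazhdan and Lubotzky \cite{KKL} and by Evra and Kaufman \cite{EK}. Dinur and Meshulam \cite{DM} related its non-abelian form to the stability of covering maps. Dikstein and Dinur \cite{DD} proved it for arbitrary coefficient groups with the discrete metric. The discrete metric does not see an error which affects every triangle but only a small part of each fibre, and these are the errors which occur in stability problems.

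Several of our tools come from these and earlier works. The use of spectral gaps in links is due to Garland \cite{Ga}. Random cones go back to Gromov \cite{Gr} and to Lubotzky, Meshulam and Mozes \cite{LMM}. The use of a few random types, which makes the constant in Lemma~\ref{l:cone} independent of $d$, is from \cite{DD}. The random threshold in Lemma~\ref{l:threshold} is a device of Connes \cite{Co}. The idea of combining stability with a Deligne extension appears in \cite{DGLT,GT}, and a related deduction is in \cite{Do}. What we add is the replacement of each fibre by a spectral subspace over its link, together with the estimates in Lemma~\ref{l:tail} and Proposition~\ref{p:extend} which make the defect decrease.

Sections~\ref{s:links} and~\ref{s:correction} use the building only through Lemmas~\ref{l:sampling} and~\ref{l:cone}. The resulting constant $d_0$ is effective but very large. Our argument does not decide whether lattices on $\tilde{A}_n$ buildings are flexibly stable for small $n$.

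\end{document}
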